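\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{conjA}[theoA]{Conjecture}
\newtheorem{corA}[theoA]{Corollary}
\numberwithin{equation}{section}

\newcommand{\irr}{\operatorname{Irr}}
\newcommand{\ibr}{\operatorname{IBr}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\n}{\mathbf{N}}
\newcommand{\ce}{\mathbf{C}}
\newcommand{\z}{\mathbf{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{\bf The Isaacs--Navarro congruence and\\ central isomorphic character triples}
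\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite group and every prime $p$, we construct an automorphism-equivariant McKay bijection that gives central isomorphic character triples and preserves degrees modulo $p$ up to sign. In particular, the congruence refinement of the McKay Conjecture proposed by Isaacs and Navarro in 2002 holds.
\end{abstract}

\section{Introduction}

Let $p$ be a prime, $G$ a finite group and $P$ a Sylow $p$-subgroup of $G$, and write $\irr_{p'}(G)$ for the set of irreducible characters of $G$ of degree prime to $p$. The McKay Conjecture, now a theorem of Cabanes and Sp\"ath \cite{CS26}, asserts that $|\irr_{p'}(G)|=|\irr_{p'}(\n_G(P))|$. Isaacs and Navarro predicted that the degrees on the two sides are also related. For an integer $k$ prime to $p$, let $M_k(G)$ be the number of $\chi\in\irr(G)$ with $\chi(1)\equiv\pm k\pmod p$.

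\begin{conjA}[{\cite[Conjecture A]{IN02}}]\label{conj:IN}
For every $k$ prime to $p$ we have $M_k(G)=M_k(\n_G(P))$.
\end{conjA}

The proof of the McKay Conjecture gives more than an equality of numbers. Refining the reduction of Isaacs, Malle and Navarro \cite{IMN07}, Rossi \cite[Theorem B]{Ros23} showed that the inductive McKay condition passes from quasi-simple groups to all finite groups. Consequently every finite group has an equivariant McKay bijection that gives central isomorphic character triples \cite[Theorem B]{CS26}. This statement does not compare the degrees of corresponding characters. Our main result adds that comparison.

\begin{theoA}\label{thm:main}
Let $G\unlhd A$ be finite groups, $p$ a prime and $P$ a Sylow $p$-subgroup of $G$. There is an $\n_A(P)$-equivariant bijection $\Omega:\irr_{p'}(G)\to\irr_{p'}(\n_G(P))$ such that every $\chi\in\irr_{p'}(G)$ satisfies
$$\left(A_\chi,G,\chi\right)\geq_c\left(\n_A(P)_\chi,\n_G(P),\Omega(\chi)\right)\qquad\text{and}\qquad\Omega(\chi)(1)\equiv\pm\chi(1)\pmod p.$$
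\end{theoA}

\begin{corA}\label{cor:main}
Conjecture \ref{conj:IN} holds for all finite groups and all primes.
\end{corA}

For $p\leq3$ the congruence is automatic and Theorem \ref{thm:main} is the theorem of Cabanes and Sp\"ath. For $p\geq5$, Conjecture \ref{conj:IN} has, to our knowledge, remained open. It was known for the sporadic simple groups \cite{IN02}, for the symmetric and alternating groups and their covers \cite{Fon03,Nat09,Gra11}, and for groups with trivial intersection Sylow subgroups \cite{AE05}. Sp\"ath \cite{Spa13} reduced its blockwise version to a refinement of the inductive Alperin--McKay condition. Malle \cite{Mal07,Mal14} obtained degree congruences for groups of Lie type, and our calculation for those groups follows his method. Degrees have been tracked through the McKay reduction before, by Hung, Mart\'inez and Navarro \cite{HMN25}, in connection with an inequality. The Galois refinement from \cite{IN02} is a different statement, proved by Ruhstorfer and Schaeffer Fry \cite{RSF25}; see also \cite{Che26} for a reduction involving blocks and Galois automorphisms. We do not claim that our bijection is compatible with blocks or with Galois automorphisms.

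Our proof uses the classification of finite simple groups, the constructions behind \cite{CS26}, and data from the Atlas \cite{Atlas}. Four groups with exceptional Schur multiplier escape the generic arguments. We treat them by means of a cubic congruence for generalised decomposition numbers. For the covers of ${}^2E_6(2)$ at $p=5$, and only there, we take the number of characters in certain blocks from the blockwise Alperin weight conjecture, proved in the preprint \cite{Ope26}.

Section 2 records how degrees behave under the standard constructions with character triples. Section 3 studies blocks of defect two. Quasi-simple groups are treated in Section 4, and Theorem \ref{thm:main} is proved in Section 5. From now on we assume $p\geq5$.

\section{Preliminaries on character triples}

We use the relation $\geq_c$ of \cite[Definition 10.14]{Nav18}. It is transitive, and related characters lie over the same character of the centre. By the butterfly theorem \cite[Theorem 2.16]{Spa18}, it depends on the ambient group only through the automorphisms which that group induces. If $\nu$ is a character of a central subgroup of $G$, then $M_k(G\mid\nu)$ is defined like $M_k(G)$, counting only characters over $\nu$. We define $M_k(B)$ for a block $B$ in the same way.

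Let $G\unlhd A$, let $P$ be a Sylow $p$-subgroup of $G$ and let $\n_G(P)\leq M\leq G$ be $\n_A(P)$-stable. We write $G\succeq_AM$ if there is an $\n_A(P)$-equivariant bijection $\Omega:\irr_{p'}(G)\to\irr_{p'}(M)$ with
\begin{equation}\label{eq:good}
\left(A_\chi,G,\chi\right)\geq_c\left(M\n_A(P)_\chi,M,\Omega(\chi)\right)\quad\text{and}\quad\Omega(\chi)(1)\equiv\pm\chi(1)\pmod p
\end{equation}
for all $\chi$. Thus Theorem \ref{thm:main} says that $G\succeq_A\n_G(P)$. By transitivity, this follows once $G\succeq_AM$ and Theorem \ref{thm:main} holds for $M\unlhd M\n_A(P)$.

\begin{prop}\label{prop:lift}
Let $K\leq G$ be normal subgroups of $A$, let $P$ be a Sylow $p$-subgroup of $G$ and put $Q=P\cap K$. If $K\succeq_A\n_K(Q)$, then $G\succeq_A\n_G(Q)$.
\end{prop}

\begin{proof}
Let $\Omega$ be the bijection for $K$ and put $H=\n_G(Q)$. By \cite[Proposition 2.4]{Ros23}, there is an $\n_A(Q)$-equivariant bijection
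$$\Phi:\irr(G\mid\irr_{p'}(K))\to\irr(H\mid\irr_{p'}(\n_K(Q)))$$
giving central isomorphic character triples. For $\chi$ over $\vartheta$, it is constructed by taking the Clifford correspondent in $\irr(G_\vartheta\mid\vartheta)$, applying the character triple isomorphism onto $\irr(H_\vartheta\mid\Omega(\vartheta))$, and inducing to $H$. Character triple isomorphisms preserve degree ratios, and $|G:G_\vartheta|=|H:H_\vartheta|$ because $G=KH$. Hence
\begin{equation}\label{eq:ratio}
\chi(1)/\vartheta(1)=\Phi(\chi)(1)/\Omega(\vartheta)(1).
\end{equation}
So $\Phi$ restricts to a bijection $\irr_{p'}(G)\to\irr_{p'}(H)$ satisfying \eqref{eq:good}.
\end{proof}

\begin{lem}\label{lem:glauberman}
Let $K=L\rtimes P\unlhd A$, where $L$ is a $p'$-group and $P$ is a $p$-group. Then $K\succeq_A\n_K(P)$.
\end{lem}

\begin{proof}
By \cite[Theorem 5.13 and Corollary 5.14]{NS14}, there is an equivariant bijection giving central isomorphic character triples which maps $\irr_{p'}(K\mid\vartheta)$ onto $\irr_{p'}(\n_K(P)\mid\vartheta^*)$ for each $P$-invariant $\vartheta\in\irr(L)$. Here $\vartheta^*\in\irr(\ce_L(P))$ is the Glauberman correspondent. The characters in these two sets have degrees $\vartheta(1)$ and $\vartheta^*(1)$ respectively. Finally, $\vartheta_{\ce_L(P)}=e\vartheta^*+p\Delta$, where $e\equiv\pm1\pmod p$ and $\Delta$ is a character or zero \cite[Theorem 2.9]{Nav18}.
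\end{proof}

\begin{lem}\label{lem:product}
Let $K\unlhd A$ be perfect with $K/\z(K)\cong S^n$, where $S$ is non-abelian simple. If Theorem \ref{thm:main} holds for the universal covering group $\wh S$ of $S$, then it holds for $K\unlhd A$.
\end{lem}

\begin{proof}
Let $\Omega$ be the bijection for $\wh S\unlhd\wh S\rtimes\aut(\wh S)$. The group $K$ is a central quotient of $\wh S^{\,n}$. The proof of \cite[Theorem 10.25]{Nav18} shows that $\chi_1\times\dots\times\chi_n\mapsto\Omega(\chi_1)\times\dots\times\Omega(\chi_n)$ induces an equivariant bijection for $K$ that gives central isomorphic character triples. The congruences for the factors multiply.
\end{proof}

When at most one outer automorphism is present, it is enough to count characters.

\begin{lem}\label{lem:two}
Let $X\leq Y$ with $|Y:X|\leq2$ and $\ce_Y(X)=\z(X)\leq\z(Y)$. Let $P$ be a Sylow $p$-subgroup of $X$ and let $\nu\in\irr(\z(X))$. Suppose that
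\begin{equation}\label{eq:count}
M_k(J\mid\nu)=M_k(\n_J(P)\mid\nu)\qquad\text{for all $k$ prime to $p$}
\end{equation}
holds for $J=X$ and for $J=Y$. Then there is an $\n_Y(P)$-equivariant bijection $\irr_{p'}(X\mid\nu)\to\irr_{p'}(\n_X(P)\mid\nu)$ satisfying \eqref{eq:good} with $A=Y$.
\end{lem}

\begin{proof}
We may assume $|Y:X|=2$. Consider the characters over $\nu$ of degree $\equiv\pm k$. Let $\alpha_k$ be the number of $\n_Y(P)$-invariant ones for $X$ minus the number for $\n_X(P)$. Let $\beta_k$ be the same difference for orbits of length two. The hypothesis says that $\alpha_k+2\beta_k=0$ and $2\alpha_{2k}+\beta_k=0$. Thus $\beta_k=4\beta_{2k}$, and iterating gives $\beta_k=4^{p-1}\beta_k$. So all $\alpha_k$ and $\beta_k$ vanish, and there is an equivariant bijection satisfying the congruence. Invariant characters extend to $Y$ and $\n_Y(P)$ respectively. As $\ce_Y(X)=\z(X)$, any pair of extensions gives $\geq_c$.
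\end{proof}

\section{Blocks of defect two}

Let $\mathcal O$ be a sufficiently large $p$-adic valuation ring, with maximal ideal $\mathfrak p$ and residue field $\mathbb F$. We first recall a consequence of the theory of cyclic blocks \cite{Dad66}. Suppose that a group has a cyclic Sylow $p$-subgroup $\langle u\rangle\neq1$ with normaliser $N$. Take a block of maximal defect with canonical character $\theta$ and inertial index $e$. Its non-exceptional characters $\chi$ and its exceptional characters $\chi'$ satisfy
\begin{equation}\label{eq:cyclic}
\chi(1)\equiv\chi(u)=\pm|N:N_\theta|\theta(1),\qquad\chi'(1)\equiv\pm e|N:N_\theta|\theta(1)\pmod p.
\end{equation}
When the exceptional multiplicity is one, any vertex of the Brauer tree may be called exceptional.

For the rest of this section, $J$ is a finite group with Sylow $p$-subgroup $P\cong C_p\times C_p$, and $N=\n_J(P)$. Let $B$ be a block of maximal defect, with Brauer correspondent $b$ and canonical character $\theta\in\irr(\ce_J(P)/P)$. All characters in $B$ and $b$ have $p'$-degree. Put $E=N_\theta/\ce_J(P)\leq\mathrm{GL}_2(p)$. We assume that
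\begin{equation}\label{eq:hyp}
\text{$\theta$ extends to $N_\theta$, and $E$ contains the scalar matrices.}
\end{equation}
In particular $|\irr(b)|=|\irr(P\rtimes E)|$.

Fix $1\neq x\in P$ and put $C=\ce_J(x)$, $e=|\ce_E(x)|$ and $m=(p-1)/e$. Let $r$ be the length of the $\ce_N(x)$-orbit of $\theta$. Let $c$ be the block of $C$ induced from the block of $\theta$, with idempotent $1_c$. It dominates a block $\bar c$ of $C/\langle x\rangle$ of defect one and inertial index $e$. Restrict the non-exceptional characters of $\bar c$ to the $p$-regular elements and multiply them by their signs in \eqref{eq:cyclic}. This gives a basis $\varphi_1,\dots,\varphi_e$ of $\ZZ\ibr(c)$ with $\varphi_i(1)\equiv r\theta(1)\pmod p$, in which each of the $m$ exceptional characters restricts to $\pm\sum_i\varphi_i$. For $\chi\in\irr(B)$, define $v_\chi=(v_{\chi,1},\dots,v_{\chi,e})$ and $s_\chi=s^x_\chi$ by
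$$\chi(x1_cg)=\sum_iv_{\chi,i}\varphi_i(g)\quad\text{for $p$-regular }g\in C,\qquad s_\chi=\sum_iv_{\chi,i}.$$
The $v_{\chi,i}$ are the generalised decomposition numbers with respect to this basis.

\begin{lem}\label{lem:relations}
The following statements hold, where the sums run over $\chi\in\irr(B)$.
\begin{enumerate}
\item We have $v_\chi\in\ZZ^e$ and $\sum v_{\chi,i}v_{\chi,j}=p(\delta_{ij}+m)$. If $1\neq y\in P$ is not $E$-conjugate to $x$, then $\sum s^x_\chi s^y_\chi=0$.
\item We have $\chi(1)\equiv|N:N_\theta|\,\theta(1)\,s_\chi\pmod p$. In particular $p\nmid s_\chi$.
\item We have $\sum f(v_\chi)/s_\chi\equiv0\pmod p$ for every cubic form $f$ with integer coefficients.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $g\in N_\theta$ act on $P$ as a scalar $a$. Then $g$ normalises $C$ and fixes $c$. The irreducible Brauer characters of the Brauer correspondent of $\bar c$ are induced from the characters $\wh\theta\mu$ of $\ce_{N_\theta}(x)$, where $\wh\theta$ is an extension of $\theta$ to $N_\theta$ and $\mu\in\irr(\ce_E(x))$. They are fixed by $g$, since $g$ is central in $E$. Green correspondence gives an automorphism-equivariant bijection between these characters and $\ibr(\bar c)$ \cite[Lemma 5.1]{KS16}. So $g$ fixes $\ibr(c)$ pointwise, and the generalised decomposition numbers for $(x,c)$ and $(x^a,c)$ coincide. As $a$ is arbitrary, they are rational integers. The two equations are Brauer's orthogonality relations.

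(ii) The central character of $\chi$ takes the value $|J:P|\chi(x1_c)/\chi(1)$ on $\tr_P^J(x1_c)$. Modulo $\mathfrak p$, this is the value of the central character of $\theta$ on
$$\br_P\left(\tr_P^J(x1_c)\right)=\tr_P^N\left(x\br_P(1_c)\right),$$
which is $r|N_\theta:P|$. Now use $\chi(x1_c)\equiv r\theta(1)s_\chi$ and $|J:N|\equiv1\pmod p$.

(iii) Put $Q=\langle x\rangle$. By Gasch\"utz's theorem, $C=Q\times C_1$ for some $C_1$. Take $a_1,a_2,a_3\in\mathcal OC$ and put $z_i=\tr_Q^J(a_i)$. The coefficient of the identity in $z_1z_21_Ba_3$ is
\begin{equation}\label{eq:cubic}
\frac{|J|}{p^2}\sum\frac{\chi(a_1)\chi(a_2)\chi(a_3)}{\chi(1)}.
\end{equation}
As $a_3\in\mathcal OC$, this lies in $\mathfrak p$ provided that $\br_Q(z_1z_21_B)=0$. We have
$$\br_Q(z_i)\in\tr_Q^C(\mathbb FC)=\mathbb FQ\otimes\tr_1^{C_1}(\mathbb FC_1),$$
and the Higman ideal $\tr_1^{C_1}(\mathbb FC_1)$ lies in the socle of $\mathbb FC_1$. Since $P$ is abelian, $\br_Q(1_B)$ is a sum of idempotents of blocks of $C_1$ of defect one. The socle of such a block lies in its radical, and hence has square zero. So \eqref{eq:cubic} does lie in $\mathfrak p$.

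Irreducible Brauer characters are linearly independent modulo $\mathfrak p$. Therefore, for each $j$, some $\mathcal O$-combination $a$ of the elements $x1_cg$ with $g$ $p$-regular satisfies $\chi(a)=v_{\chi,j}$ for all $\chi\in\irr(B)$. Substitute such elements in \eqref{eq:cubic} and apply (ii).
\end{proof}

Enumerating the solutions of the orthogonality relations is Brauer's classical method, used for instance in \cite{Rou94,Sam15}. In parts (ii) and (iii) of the next lemma those relations alone admit further solutions, which the cubic congruence removes. We write $n^{(j)}$ for $j$ copies of $n$.

\begin{lem}\label{lem:solutions}
Put $\kappa=|\irr(B)|$.
\begin{enumerate}
\item Let $(p,e)=(5,2)$. If $\kappa=20$, the numbers $|s_\chi|$ are $1^{(10)},2^{(10)}$. If $\kappa=16$, they are $1^{(8)},2^{(6)},3^{(2)}$, and the two characters with $|s_\chi|=3$ have different vectors $v_\chi$.
\item If $(p,e,\kappa)=(5,4,20)$, then exactly ten of the $s_\chi$ are congruent to $\pm2$ modulo $5$.
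\item If $(p,e,\kappa)=(7,3,27)$, the numbers $|s_\chi|$ are either $1^{(9)},2^{(9)},3^{(6)},4^{(3)}$ or $1^{(21)},3^{(5)},9$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $\chi$. The quadratic and cubic relations for $x$ are unchanged when a vector $v$ is replaced by $-v$.

(i) Put $t=v_1-v_2$. Then $t\equiv s\pmod2$, $\sum s^2=50$, $\sum t^2=10$ and $\sum st=0$. In particular, at least $\kappa-10$ of the $s$ are even. Since $\sum(s^2-1)=50-\kappa$, this forces the stated values. Let $\kappa=16$. The ten odd $s$ have $t=\pm1$ and the others have $t=0$. Change signs so that the non-zero $t$ equal $1$. Summing over these ten vectors gives $\sum s=0$ and, using $f=t^3$, also $\sum1/s\equiv0\pmod5$. Now $1/s\equiv s$ for $s=\pm1$, while $1/s\equiv-s$ for $s=\pm3$. So the two values $\pm3$ have opposite signs, as required.

(ii) Regard $w=(v_1,\dots,v_4,0)$ as an element of $\ZZ^5/\ZZ(1,\dots,1)$. Choose its sign and its representative so that its coordinate sum is $1$ or $2$. We may use this sum as $s$ in the cubic relations. The quadratic relations give $\sum\rho(w)=100$, where
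$$\rho(w)=\sum_{i<j}(w_i-w_j)^2=5\sum_iw_i^2-s^2,$$
and also
\begin{equation}\label{eq:disjoint}
\sum(w_i-w_j)(w_k-w_l)=0\qquad\text{for distinct }i,j,k,l.
\end{equation}
Let $\varepsilon_i$ denote the standard basis vectors. For $s=1$ the least value of $\rho$ is $4$, attained at the $\varepsilon_i$. For $s=2$ it is $6$, attained at the $\varepsilon_i+\varepsilon_j$ with $i\neq j$. Call all other vectors \emph{long}; for them, $\rho$ exceeds the minimum by a positive multiple of $10$. If $n$ vectors have $s=2$, the total excess is $20-2n$. So $n\in\{0,5,10\}$. The cubics
$$\Delta_{ijk}=(w_i-w_j)(w_j-w_k)(w_k-w_i)$$
vanish on the vectors that are not long. Hence, if there is only one long vector, its coordinates take at most two values modulo $5$.

Suppose $n=5$. There is one long vector, of excess $10$, and it must have the form $2\varepsilon_i$. Let $n_{ij}$ be the multiplicity of $\varepsilon_i+\varepsilon_j$, so that the ten numbers $n_{ij}$ add up to $4$. Equation \eqref{eq:disjoint} and the cubic $(w_i-w_j)^2(w_k-w_l)$ give
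$$n_{ik}-n_{il}-n_{jk}+n_{jl}=0,\qquad n_{ik}-n_{il}+n_{jk}-n_{jl}\equiv0\pmod5.$$
Thus all $n_{ij}$ are congruent modulo $5$. Their sum is then divisible by $5$, a contradiction.

Suppose $n=0$. Now only long vectors contribute to \eqref{eq:disjoint}. A single long vector would be a permutation of $(1,1,1,-1,-1)$, which violates \eqref{eq:disjoint}. So there are two, and we may take them to be $w=(1,1,-1,0,0)$ and a permutation $w'$ of $w$. The same cubics $\Delta_{ijk}$ must vanish on both, whence $w'=w$ or $w'=(0,0,-1,1,1)$. In both cases $\sum(w_1-w_4)(w_2-w_5)=2$, a contradiction. Therefore $n=10$.

(iii) Let $\omega$ be a primitive cube root of unity and put $\tau=v_1+\omega v_2+\omega^2v_3$. Then $\tau\equiv s$ modulo $1-\omega$, and
$$\sum s^2=147,\qquad\sum|\tau|^2=21,\qquad\sum\tau^2=\sum s\tau=0.$$
The numbers $h=s^2+8|\tau|^2-9$ are non-negative and add up to $72$. Choose signs so that $s\equiv1\pmod3$ whenever $3\nmid s$. Call $v$ \emph{axial} if two of its coordinates are equal, that is, if $\tau=a\omega^i$ with $a\in\ZZ$. If $a=0$, then $|s|=3,6,9$ and $h=0,27,72$ respectively. If $|a|\geq3$, then $h\geq72$. The other axial vectors are as follows.
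$$\begin{array}{c|ccccc|cccc}
a&1&1&1&1&1&-2&-2&-2&-2\\
s&1&-2&4&-5&-8&1&-2&4&-5\\ \hline
h&0&3&15&24&63&24&27&39&48\\
a^3/s\bmod7&1&3&2&4&6&6&4&5&3
\end{array}$$

We claim that all vectors are axial. The cubic $\Delta=(v_1-v_2)(v_2-v_3)(v_3-v_1)$ vanishes on axial vectors. A non-axial vector has either $|\tau|^2=3$, $\Delta=\pm2$ and $(|s|,h)\in\{(3,24),(6,51)\}$, or $|\tau|^2=7$, $\Delta=\pm6$ and $h=s^2+47$. Suppose that one occurs. Then $\sum h=72$ and $\sum\Delta/s\equiv0\pmod7$ imply that there are exactly two, both with $|\tau|^2=|s|=3$. The cubic $\tau^3+\bar\tau^3$ vanishes on these two. So the axial vectors satisfy $\sum a^2=15$, $\sum h=24$ and $\sum a^3/s\equiv0$. By the table, their non-zero values of $h$ are $3^{(8)}$, or $3^{(3)},15$, or a single $24$ with $a=1$, or a single $24$ with $a=-2$. In these cases $\sum a^3/s\equiv3,1,4,3$ respectively. This contradiction proves the claim.

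Group the vectors with $\tau\neq0$ according to the three axes $\ZZ\omega^i$. From $\sum\tau^2=\sum s\tau=0$ we see that $\sum a^2=7$ on each axis, and that $\sigma=\sum as$ is the same on all three axes. The cubic $(v_1-v_2)^2(v_1-v_3)$ and its cyclic shifts give $\sum a^3/s\equiv0\pmod7$ on each axis. An axis carries either seven vectors with $a=1$, or three with $a=1$ and one with $a=-2$. Running through the table, we find the following possibilities for $\sigma$ and the total $H\leq72$ of $h$ on one axis.
$$\begin{array}{c|c|c|c|c|c|c}
\sigma&7&1&-14&-5&-2&-17,-11,-8,4,10,16\\ \hline
H&0,\,27&24&21,\,48&30,\,57,\,66&45,\,63&\geq51
\end{array}$$
Three entries with the same $\sigma$, together with terms $27$ and $72$ from vectors with $\tau=0$, must add up to $72$. One solution is $\sigma=1$: each axis has $s=1,1,1,-2,-2,-2,4$, and the other six vectors have $|s|=3$. The only other solution is $\sigma=7$ with $H=0$ on each axis, where the other six vectors have $|s|=3^{(5)},9$.
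\end{proof}

Call a block \emph{balanced} if its numbers $M_k$ do not depend on $k$. We need two reflection groups. The group $G_8\leq\mathrm{GL}_2(5)$ has order $96$ and trivial Schur multiplier. It has $\mathbf O_2(G_8)=G(4,2,2)$, of order $16$, with quotient $S_3$. The group $G_5=C_3\times\mathrm{SL}_2(3)\leq\mathrm{GL}_2(7)$ has index two in its normaliser $G_5^+=C_3\times2.S_4$. Both $G_5$ and $G_5^+$ have quaternion Sylow $2$-subgroups. All these groups contain the scalars.

\begin{cor}\label{cor:balanced}
Assume \eqref{eq:hyp} and $|\irr(B)|=|\irr(b)|$.
\begin{enumerate}
\item If $p=5$ and $G(4,2,2)\leq E\leq G_8$, or if $p=7$ and $E=G_5$, then $B$ and $b$ are balanced.
\item If $p=7$ and $E=G_5^+$, then $b$ is balanced, and $B$ is balanced unless $M_k(B)=1$ for some $k$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $p=5$. For $|E|=16,32,48,96$ we can choose $x$ with $(e,\kappa)=(2,16)$, $(2,20)$, $(2,16)$, $(4,20)$ respectively. Lemmas \ref{lem:relations}(ii) and \ref{lem:solutions}, applied to $J$ and to $N$, give the result.

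Let $p=7$. The character degrees of $P\rtimes E$ are $1^{(9)},2^{(9)},3^{(3)},24^{(6)}$ for $G_5$, and $1^{(6)},2^{(9)},3^{(6)},4^{(3)},48^{(3)}$ for $G_5^+$. So $b$ is balanced, and $(e,\kappa)=(3,27)$ for every $x$. If $B$ is not balanced, then the second alternative of Lemma \ref{lem:solutions}(iii) holds for every $x$, and some $M_k(B)$ equals $1$. The group $G_5$ has two orbits on $P\setminus\{1\}$, say those of $x$ and $y$. We have $s_\chi^x\equiv s_\chi^y\pmod7$, and $\pm1,\pm3,\pm9$ are distinct modulo $7$. Thus $s^x_\chi=s^y_\chi$ for all $\chi$, contrary to Lemma \ref{lem:relations}(i).
\end{proof}

\section{The inductive condition}

This section proves the following statement. Its hypothesis will be supplied by the induction in Section 5.

\begin{theo}\label{thm:simple}
Let $S$ be a non-abelian simple group of order divisible by $p$. Assume that Theorem \ref{thm:main} holds whenever $|G:\z(G)|<|S|$. Then it holds for the universal covering group $\wh S$ of $S$.
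\end{theo}

We keep this hypothesis throughout the section. It suffices to take one $\nu\in\irr(\z(\wh S))$ from each $\aut(\wh S)$-orbit and to construct the bijection over $\nu$, equivariantly for the stabiliser of $\nu$. As $\geq_c$ is preserved by inflation, we may work in $X=\wh S/\ker\nu$. Put $Z=\z(X)$. In Propositions \ref{prop:sporadic} and \ref{prop:exceptional} we have $|\out(S)_\nu|\leq2$, and we fix a group $Y\geq X$ with $Y/Z=\aut(S)_\nu$. By Lemma \ref{lem:two} and the butterfly theorem, it is then enough to prove \eqref{eq:count} for $J\in\{X,Y\}$.

\begin{prop}\label{prop:cyclic}
Theorem \ref{thm:simple} holds if $S$ has cyclic Sylow $p$-subgroups.
\end{prop}

\begin{proof}
Koshitani and Sp\"ath \cite{KS16} verify the inductive Alperin--McKay condition for blocks of $\wh S$ with cyclic defect groups. This yields an equivariant bijection onto $\irr_{p'}(\n_{\wh S}(P))$ that gives central isomorphic character triples. By construction, it maps each block to its Brauer correspondent and matches their exceptional characters. The congruence follows from \eqref{eq:cyclic}.
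\end{proof}

For the rest of the section, the Sylow $p$-subgroups of $S$ are not cyclic.

\begin{prop}\label{prop:lie}
Let $S=G/\z(G)$, where $G=\mathbf G^F$ for a simple simply connected algebraic group $\mathbf G$ with Steinberg endomorphism $F$. Then Theorem \ref{thm:main} holds for $G$.
\end{prop}

\begin{proof}
Let $q$ be the usual parameter of $F$, which is an odd power of $\sqrt2$ in type ${}^2F_4$. Types ${}^2B_2$ and ${}^2G_2$ do not occur, as their Sylow $p$-subgroups are cyclic. Take a regular embedding $\mathbf G\leq\wt{\mathbf G}$ and put $\wt G=\wt{\mathbf G}^F$.

Suppose first that $p$ is the defining characteristic. Let $\Omega$ be any equivariant bijection giving central isomorphic character triples, as provided by \cite{Spa12} or \cite[Theorem B]{CS26}. Apply \eqref{eq:ratio} to $G\unlhd\wt G$. It then suffices to show that all $p'$-degrees of $\wt G$ and of $\n_{\wt G}(P)$ are $\equiv\pm1\pmod p$. As $p\geq5$, non-trivial unipotent characters have degree divisible by $p$ \cite[Theorem 6.8]{Mal07}. By Jordan decomposition, the $p'$-degrees of $\wt G$ have the form $|\wt G^*:\ce_{\wt G^*}(s)|_{p'}$. This is a product of cyclotomic polynomials evaluated at $q$, and so is $\equiv\pm1$. Next, $\n_{\wt G}(P)=P\rtimes\wt T$ for a torus $\wt T$. We have $P/P'\cong\prod_o\mathbb F_{q^{|o|}}$, where $o$ runs over the $F$-orbits of simple roots. Since $\z(\wt{\mathbf G})$ is connected, $\wt T$ acts on $P/P'$ as the full group $\prod_o\mathbb F_{q^{|o|}}^\times$. Hence the local $p'$-degrees are products of numbers $q^{|o|}-1$, as required.

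Now let $p$ be a non-defining prime. Let $\zeta$ be the root of unity of $p'$-order with $\zeta\equiv q\pmod{\mathfrak p}$. Let $\mathbf S$ be a Sylow torus of $\mathbf G$ for the cyclotomic polynomial vanishing at $\zeta$ (in the sense of \cite{BMM93} for ${}^2F_4$). Put
$$M=\n_G(\mathbf S),\qquad\wt M=\n_{\wt G}(\mathbf S),\qquad\mathbf L=\ce_{\wt{\mathbf G}}(\mathbf S),\qquad W=\wt M/\mathbf L^F.$$
As $p\geq5$, we may assume that $\n_G(P)\leq M<G$ \cite{Mal07}, and $M$ is $\aut(G)_P$-stable.

We recall what the verification of the inductive McKay condition provides. It applies the criterion \cite[Theorem 2.12]{Spa12} to the bijection of \cite[Section 6]{CS17a}; see \cite[Theorem 2.4]{CS19} and its proof, which also covers $G$ when $G\neq\wh S$. The hypotheses are established in \cite{MS16,CS17a,CS17b,CS19,Spa25,CS26}. For the groups treated in \cite{CS13}, including ${}^2F_4$, the same parametrisation is used with $\wt G=G$. One obtains an $\aut(G)_P$-equivariant bijection $\Omega:\irr_{p'}(G)\to\irr_{p'}(M)$ giving central isomorphic character triples, and a bijection
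$$\wt\Omega:\irr(\wt G\mid\irr_{p'}(G))\to\irr(\wt M\mid\irr_{p'}(M)),$$
with the following properties.
\begin{enumerate}
\item The map $\wt\Omega$ commutes with multiplication by $\irr(\wt G/G)$ and sends $\irr(\wt G\mid\chi)$ onto $\irr(\wt M\mid\Omega(\chi))$. Restriction from $\wt G$ to $G$, and from $\wt M$ to $M$, is multiplicity free.
\item Corresponding characters $\wt\chi$ and $\wt\psi=\wt\Omega(\wt\chi)$ have a common label $(s,\lambda,\eta)$. Here $s\in\mathbf L^{*F}$ is semisimple, with centralisers $\mathbf H$ in $\wt{\mathbf G}^*$ and $\mathbf K$ in $\mathbf L^*$; the character $\lambda$ of $\mathbf K^F$ is unipotent; and $\eta\in\irr(W_0)$, where $W_0=\n_{\mathbf H^F}(\mathbf K,\lambda)/\mathbf K^F$. The character $\wt\chi$ has Jordan label $(s,\gamma)$, where $\gamma$ is labelled by $\eta$ in the generalised Harish-Chandra series of $(\mathbf K,\lambda)$. If $\xi\in\irr(\mathbf L^F)$ has Jordan label $(s,\lambda)$, then $W_\xi\cong W_0$, and $\wt\psi$ is induced from the product of $\eta$ with an extension of $\xi$ to $\wt M_\xi$.
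\end{enumerate}

By (i), the ratios $\wt\chi(1)/\chi(1)$ and $\wt\psi(1)/\Omega(\chi)(1)$ both equal the order of the stabiliser of $\wt\chi$ in $\irr(\wt G/G)$. So we must show that the rational number $\wt\chi(1)/\wt\psi(1)$ is $\equiv\pm1\pmod{\mathfrak p}$. Note that its numerator and denominator may be divisible by $p$.

Let $I_{\mathbf K}^{\mathbf H}(t)$ be the quotient of the order polynomials of $\mathbf H$ and $\mathbf K$, with powers of $t$ removed. By \cite[Theorem 5.24]{BMM93}, the generic degrees satisfy
$$\deg_\gamma(t)=\pm I_{\mathbf K}^{\mathbf H}(t)\deg_\lambda(t)D_\eta(t),$$
where $D_\eta$ is a rational function with $D_\eta(\zeta)=\eta(1)/|W_0|$. Applied to the trivial character of $\wt G$, this also gives $I_{\mathbf L}^{\wt{\mathbf G}}(\zeta)=\pm|W|$. By (ii) and the degree formula for Jordan decomposition,
$$\wt\chi(1)=\pm I_{\mathbf L}^{\wt{\mathbf G}}(q)D_\eta(q)\xi(1),\qquad\wt\psi(1)=\frac{|W|}{|W_0|}\eta(1)\xi(1).$$
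Hence $\wt\chi(1)/\wt\psi(1)=f(q)$ for a rational function $f$ with $f(\zeta)=\pm1$. Each zero or pole $\omega$ of $f$ is $0$ or a root of unity, and $\omega\neq\zeta$. Normalise the valuation so that $p$ has value $1$. Then $q-\zeta$ has value at least $1$, because it lies in an unramified extension of $\mathbb Q_p$. On the other hand, $\zeta-\omega$ has value at most $1/(p-1)$. Therefore
$$\frac{q-\omega}{\zeta-\omega}=1+\frac{q-\zeta}{\zeta-\omega}\equiv1\pmod{\mathfrak p},$$
and so $f(q)\equiv f(\zeta)=\pm1$. This proves $G\succeq_AM$ for $A=G\rtimes\aut(G)$. Since $|M:\z(M)|<|S|$, the result follows by transitivity.
\end{proof}

\begin{prop}\label{prop:sporadic}
Theorem \ref{thm:simple} holds if $S$ is alternating, sporadic or the Tits group.
\end{prop}

\begin{proof}
We verify \eqref{eq:count}. For $S=A_n$ we have $n\geq10$, and \eqref{eq:count} follows from Conjecture \ref{conj:IN} for $S_n$, $A_n$ and their double covers \cite{Fon03,Nat09,Gra11}. For $J=S$ sporadic, it is checked in \cite{IN02}. For the Tits group and $McL$ we have $p=5$ and $P$ is a trivial intersection subgroup. In that situation the blockwise form of Conjecture \ref{conj:IN} holds by \cite{AE05}.

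Suppose that $S$ is sporadic and $P$ is abelian. By \cite{Rou94,Sam15}, each block $B$ of $J$ of maximal defect is perfectly isometric to its Brauer correspondent in $N=\n_J(P)$. This is known to imply the congruence, and we recall why. Let $[\ ,\ ]^0$ be the inner product over $p$-regular elements. For $\chi\in\irr(B)$ of $p'$-degree,
$$|J|\,[\chi,\chi]^0\equiv\chi(1)^2\sum_K\frac{\omega_\chi(K)\omega_\chi(K^{-1})}{|K|}\pmod{\mathfrak p},$$
where $\omega_\chi$ is the central character and $K$ runs over the $p$-regular classes of $p'$-size. The left side is a unit \cite[Theorem 3.24]{Nav98}. By the correspondence $K\mapsto K\cap\ce_J(P)$, the sum is the same modulo $\mathfrak p$ for $B$ and its Brauer correspondent. A perfect isometry $\chi\mapsto\pm\psi$ preserves heights and $[\ ,\ ]^0$, and $|J:N|\equiv1\pmod p$. Hence $\chi(1)^2\equiv\psi(1)^2\pmod p$.

This leaves the groups $J\neq S$ for $S=HS,Ru,Co_1,HN,\mathbb B$ at $p=5$ and for $S=He,O'N,Fi_{24}'$ at $p=7$. The facts about these groups used below are taken from \cite{Atlas,Wil98}. In each case $P/P'\cong C_p\times C_p$, and $E=\n_J(P)/PZ$ acts faithfully on it.

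For $S=HS,Ru,Co_1,He,O'N$, the $p'$-degrees over $\nu$ are as follows.
\begin{center}\small
\begin{tabular}{l|p{0.8\textwidth}}
$HS.2$&$1^{(2)}$, $22^{(2)}$, $77^{(2)}$, $154^{(2)}$, $231^{(2)}$, $308$, $693^{(2)}$, $1056^{(2)}$, $1386^{(2)}$, $1408^{(2)}$, $1792$\\
$2.HS$&$56$, $176^{(2)}$, $616^{(2)}$, $924^{(2)}$, $1232^{(2)}$, $1792$, $1848$, $2304^{(2)}$\\
$2.HS.2$&$56^{(2)}$, $352$, $1232$, $1792^{(2)}$, $1848^{(3)}$, $2464$, $4608$\\
$2.Ru$&$28^{(2)}$, $1248^{(2)}$, $3276^{(2)}$, $4032^{(2)}$, $7308^{(2)}$, $8192^{(2)}$, $10556^{(2)}$, $34944$, $38976^{(2)}$, $48256$, $87696$, $221184$\\
$2.Co_1$&$24$, $2024$, $2576$, $4576$, $170016$, $315744$, $351624$, $5051904$, $15002624^{(2)}$, $15471456$, $17050176$, $18987696$, $40370176^{(2)}$, $59153976^{(3)}$, $139243104$, $215547904$, $247543296$, $282906624$, $313524224$, $342752256$, $517899096$\\
$He.2$&$1^{(2)}$, $102$, $306$, $680^{(2)}$, $1275^{(2)}$, $1920^{(2)}$, $2550$, $4080^{(2)}$, $4352^{(2)}$, $6528^{(2)}$, $7650^{(2)}$, $10880^{(2)}$, $14400^{(2)}$, $15300$, $22950$\\
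$O'N.2$&$1^{(2)}$, $10944^{(2)}$, $26752^{(3)}$, $37696^{(2)}$, $51832$, $58311^{(2)}$, $64790$, $116622$, $129580$, $169290^{(4)}$, $207360^{(6)}$\\
$3.O'N$&$342^{(2)}$, $495^{(2)}$, $5643^{(3)}$, $58311$, $63612$, $116622$, $122760$, $169290^{(2)}$, $169632^{(2)}$, $207360^{(3)}$, $253440^{(2)}$
\end{tabular}
\end{center}
The next table gives $E$, its orbit lengths on the non-trivial linear characters of $P$, and the numbers $M_k(J\mid\nu)$ for $1\leq k\leq(p-1)/2$ read off from these lists.
$$\begin{array}{l|c|c|c|c}
J&p&E&\text{orbits}&M_k(J\mid\nu)\\ \hline
HS.2,\ 2.Ru&5&C_4\wr C_2&8,16&10,10\\
2.HS&5&C_8\rtimes C_2\text{ (modular)}&8,16&9,4\\
2.HS.2&5&C_4\wr C_2&8,16&3,8\\
2.Co_1&5&C_4\times C_4&4,4,16&25,0\\
He.2&7&S_3\times C_6&12,18,18&12,9,4\\
O'N.2&7&D_{16}\times C_3&24,24&12,9,4\\
3.O'N&7&D_8\times C_3&12,12,24&12,7,1
\end{array}$$
We now compute the local numbers. An orbit of length $l$ has cyclic stabilisers, so it contributes $|E|/l$ characters of degree $l$ to $\irr_{p'}(\n_J(P)\mid\nu)$. The remaining characters come from projective representations of $E$. If $\nu$ extends to $\n_J(P)/P$, their degrees are the ordinary character degrees of $E$, and we obtain the last column in every row other than that of $2.HS.2$.

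The character $\nu$ extends for $2.HS$, since $E$ has trivial multiplier, and for $3.O'N$, since $E$ has cyclic Sylow $3$-subgroups. By \cite[Theorem B]{CS26}, the global and local totals over $\nu$ agree. For $2.Ru$ and $2.Co_1$ this gives $14$ and $16$ projective representations of $E$. Both numbers exceed $|E|/4$, so one of these representations is linear and $\nu$ extends. For $2.HS.2$ it gives five, and their degrees must be $2^{(4)},4$. Together with $8^{(4)},16^{(2)}$, this yields $3,8$ as required.

Let $J=HN.2$ or $J=2.\mathbb B$. The group $HN.2$ has trivial multiplier and contains a Sylow $5$-normaliser of $\mathbb B$. Modulo $P'$, this normaliser is $(C_5\rtimes C_4)^2$. So $\nu$ extends, and there are $25$ local characters of $5'$-degree over $\nu$, all of degree $\equiv\pm1$. Hence $|\irr_{5'}(J\mid\nu)|=25$. The group $J$ has a rational element $u$ of order $25$ with $\ce_J(u)=\langle u\rangle\times Z$, so $\sum_{\chi\in\irr(J\mid\nu)}\chi(u)^2=25$. Since $\chi(u)\equiv\chi(1)\pmod5$, all $25$ characters have $\chi(u)=\pm1$. This proves \eqref{eq:count}.

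Finally let $S=Fi_{24}'$ and $p=7$. Fix $k$ and $U\in\{X,Y\}$. For a chain $\mathcal C$ of $p$-subgroups of $X$ that starts at $1$ and is normalised by $P$, let $f(\mathcal C)$ be the number of $\psi\in\irr_{p'}(X_{\mathcal C}\mid\nu)$ with
$$|X_{\mathcal C}|_{p'}/\psi(1)\equiv\pm k\pmod p\qquad\text{and}\qquad XY_{\mathcal C,\psi}=U.$$
Uno's reductive conjecture holds for $S$ by \cite{ACOU08}. At maximal defect, after the standard passage from radical chains to all chains \cite{KR89}, it says that $\sum(-1)^{|\mathcal C|}f(\mathcal C)=0$. Here the sum runs over the $\n_X(P)$-classes of such chains. Define $f_0(\mathcal C)$ in the same way, using $\n_X(P)_{\mathcal C}$ and $\n_Y(P)_{\mathcal C}$ in place of $X_{\mathcal C}$ and $Y_{\mathcal C}$. Adding or deleting $P$ as the last term shows that $\sum(-1)^{|\mathcal C|}f_0(\mathcal C)=0$. For non-trivial $\mathcal C$, our standing hypothesis applies to $X_{\mathcal C}\unlhd Y_{\mathcal C}$ and, with Sylow's theorem, gives $f(\mathcal C)=f_0(\mathcal C)$. So the terms for the trivial chain agree too, and \eqref{eq:count} follows for $J=X$ and $J=Y$.
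\end{proof}

Among the simple groups of Lie type with exceptional multiplier, a non-cyclic Sylow $p$-subgroup with $p\geq5$ occurs only in $O_8^+(2)$ and $G_2(4)$ for $p=5$, and in $F_4(2)$ and ${}^2E_6(2)$ for $p=5,7$. In each case $P\cong C_p\times C_p$. Characters $\nu$ of odd order are covered by Proposition \ref{prop:lie}.

\begin{prop}\label{prop:exceptional}
In these cases, \eqref{eq:count} holds for $J\in\{X,Y\}$ when $\nu$ has even order.
\end{prop}

\begin{proof}
We use the notation of Section 3 and the local structure in \cite{Atlas,BMM93}. Let $B$ be a block of $J$ of maximal defect over $\nu$.

We first note that $|\irr(B)|=|\irr(b)|$. Unless $(S,p)=({}^2E_6(2),5)$, we have $\ce_S(P)=P$. Then $B$ is unique up to multiplication by $\irr(J/X)$, and the equality follows from \cite[Theorem B]{CS26}. In the remaining case it follows from the blockwise Alperin weight conjecture \cite{Ope26}, which implies $|\irr(B)|=|\irr(b)|$ for all blocks with abelian defect groups \cite{Alp87,KR89}. Therefore \eqref{eq:count} holds whenever all the blocks $B$ and $b$ are balanced.

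Let $S=O_8^+(2)$. We may take $Y=W(E_8)$. Then $\n_Y(P)$ lies in the normaliser $(S_5\times S_5).C_4$ of a subsystem $2A_4$. The element $-1$ has non-trivial image in $C_4$, so $\nu$ extends to $\n_Y(P)$. We have $\theta=\nu$, with $E=G(4,2,2)$ for $J=X$ and $E=C_4\wr C_2$ for $J=Y$. Corollary \ref{cor:balanced} applies.

Let $S=F_4(2)$ or ${}^2E_6(2)$. Choose a subgroup $F_4(2)\leq S$ containing $P$, and let $N_0$ be the preimage in $X$ of $\n_{F_4(2)}(P)$. Then $N_0/PZ$ is $G_8$ for $p=5$ and $G_5$ for $p=7$, and this is the full automiser of $P$ in $S$. The $2$-part of $\nu$ extends to $N_0/P$, since $G_8$ and $G_5$ have multipliers of odd order. The $3$-part extends because $F_4(2)$ has multiplier of order $2$. Fix an extension $\wh\nu$ of $\nu$ to $N_0/P$.

Suppose $p=5$. As $G_8$ has index $5$ in $\mathrm{GL}_2(5)$, we have $N=\ce_J(P)N_0$. The group $\ce_J(P)/PZ$ is trivial, $C_2$, $C_3$ or $S_3$. To see this for $J/Z={}^2E_6(2).2$, note that $\ce_S(P)=P\times C_3$ and that the outer involution with centraliser $F_4(2)$ in $S$ inverts the second factor. So there are at most three choices for $\theta$, and hence $E\geq\mathbf O_2(G_8)$. If $\theta$ is linear, then $\theta$ and $\wh\nu$ together define an extension of $\theta$ to $N_\theta=\ce_J(P)(N_0)_\theta$. Otherwise $\theta$ is the unique non-linear choice. Then $E=G_8$ has trivial multiplier, and $\theta$ extends again. Corollary \ref{cor:balanced} applies.

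Suppose $p=7$. For $J=X$ we have $\theta=\nu$ and $E=G_5$, so Corollary \ref{cor:balanced} gives $M_k(X\mid\nu)=9$ for all $k$, and likewise locally. If $J\neq X$, then $|Z|=2$ and $\theta$ is one of at most two linear characters of $2$-power order. Since $G_5$ has no subgroup of index two, $E$ is $G_5$ or $G_5^+$. Its Sylow $2$-subgroups are quaternion, so $\theta$ extends. It remains to exclude $M_k(B)=1$ when $E=G_5^+$. In that case $\ce_J(P)=PZ$, and $B$ is the only block of maximal defect over $\nu$. As $9$ is odd, some character counted by $M_k(X\mid\nu)$ is $J$-invariant. Its two extensions give $M_k(B)\geq2$.

Finally let $S=G_2(4)$. Here $\ce_Y(P)=PZ$. The automiser of $P$ is $D_{12}$ in $X$ and $C_4\times S_3$ in $Y$, where $C_4$ consists of the scalars. Take $J=Y$. There are two $E$-orbits on $P\setminus\{1\}$, say those of $x$ and $y$. Both have $e=2$, and the centralisers of $x$ and $y$ in $Y$ lie in $X$. The group $\ce_Y(x)/\langle x\rangle$ is $C_2\times A_5$ or $\mathrm{SL}_2(5)$. In either case its irreducible Brauer characters over $\nu$ have distinct degrees, so they are fixed by the elements of $N$ acting as scalars. By \cite[Lemma 5.1]{KS16}, these elements also fix both extensions of $\nu$ to $\ce_N(x)/P$. Hence $N/P$ has abelian Sylow $2$-subgroups, and $\nu$ extends to $N/P$.

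Now \eqref{eq:hyp} holds with $\kappa=16$. Lemma \ref{lem:solutions}(i) shows that $B$ and $b$ are balanced, which gives \eqref{eq:count} for $Y$. The degrees of $\n_X(P)$ over $\nu$ are $1^{(4)},2^{(2)},6^{(8)}$. In particular $|\irr_{5'}(X\mid\nu)|=14$, so exactly four characters of $B$ are induced from $X$. We identify them. By Lemma \ref{lem:relations}, the integers $(s_\chi^x-s_\chi^y)/5$ have squares adding up to $4$. So exactly four characters have $\{|s^x_\chi|,|s^y_\chi|\}=\{2,3\}$. Multiplication by the non-trivial character of $Y/X$ does not change the vectors $v_\chi$ at $x$ or at $y$. By the last assertion of Lemma \ref{lem:solutions}(i), it fixes these four characters, so they are the induced ones. Their degrees are $\equiv\pm2$, and they give eight characters of $X$ of degree $\equiv\pm1$. The other twelve characters restrict in pairs to four characters of degree $\equiv\pm1$ and two of degree $\equiv\pm2$. Thus $M_1(X\mid\nu)=12$ and $M_2(X\mid\nu)=2$, as for $\n_X(P)$.
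\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
By the classification of finite simple groups, Propositions \ref{prop:cyclic}--\ref{prop:exceptional} cover every $S$ and every $\nu$.
\end{proof}

\section{The reduction}

We follow the reductions in \cite[Section 7]{NS14} and \cite[Section 4]{Ros23}, keeping track of degrees. Let $G\unlhd A$ be a counterexample to Theorem \ref{thm:main} with $|G:\z(G)|$ as small as possible. A proper subgroup $M$ of $G$ containing $\n_G(P)$ has $|M:\z(M)|<|G:\z(G)|$. By transitivity,
\begin{equation}\label{eq:minimal}
G\succeq_AM\quad\text{implies}\quad M=G.
\end{equation}

\begin{prop}\label{prop:above}
If $K\unlhd A$ and $\z(G)<K\leq G$, then $G=K\n_G(P)$.
\end{prop}

\begin{proof}
Put $H=K\n_G(P)$. By \eqref{eq:minimal}, it suffices to prove $G\succeq_AH$. Every character in $\irr_{p'}(G)$ or $\irr_{p'}(H)$ lies over a $P$-invariant $\vartheta\in\irr_{p'}(K)$, which is unique up to $\n_G(P)$-conjugacy. It is therefore enough to take one $\vartheta$ from each $\n_A(P)$-orbit and to find an $\n_A(P)_\vartheta$-equivariant bijection $\irr_{p'}(G\mid\vartheta)\to\irr_{p'}(H\mid\vartheta)$ satisfying \eqref{eq:good}.

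A projective representation associated with $\vartheta$ defines a finite central extension $\wh A\to A_\vartheta$, with kernel $Z$ say. Let $\wh G$ and $\wh H$ be the preimages of $G_\vartheta$ and $H_\vartheta=K\n_{G_\vartheta}(P)$. By \cite[Theorem 4.1]{NS14}, the group $K$ embeds as a normal subgroup of $\wh A$, the character $\vartheta$ has an extension $\wh\vartheta\in\irr(\wh A)$, and $\ce_{\wh A}(\wh G)$ maps onto $\ce_{A_\vartheta}(G_\vartheta)$. Let $\lambda^{-1}$ be the character of $Z$ under $\wh\vartheta$.

The centre of $\wh G/K$ has index at most $|G_\vartheta:K|<|G:\z(G)|$, and $\wh H/K$ is a Sylow $p$-normaliser of $\wh G/K$. By minimality, Theorem \ref{thm:main} holds for $\wh G/K\unlhd\wh A/K$. It gives a bijection
$$\irr_{p'}(\wh G/K\mid\lambda)\to\irr_{p'}(\wh H/K\mid\lambda).$$
Multiply by the restrictions of $\wh\vartheta$ and factor out $Z$. By Gallagher's theorem, we obtain an $\n_A(P)_\vartheta$-equivariant bijection
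$$\irr_{p'}(G_\vartheta\mid\vartheta)\to\irr_{p'}(H_\vartheta\mid\vartheta).$$
The multiplication preserves $\geq_c$ by \cite[Proposition 2.5]{Ros23}. The passage to the quotient preserves it by \cite[Lemma 2.17]{Spa18} and the statement on centralisers above. Degrees on both sides are multiplied by $\vartheta(1)$, so the congruence is preserved as well.

Finally apply the Clifford correspondence on both sides. This preserves $\geq_c$ by \cite[Lemma 2.1]{Ros23}, and it multiplies degrees by $|G:G_\vartheta|$ and $|H:H_\vartheta|$ respectively. These two $p'$-numbers are congruent modulo $p$, since $|G:H|\equiv|G_\vartheta:H_\vartheta|\equiv1\pmod p$ by Sylow's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In our counterexample $\n_G(P)<G$, so $G$ is not abelian. Choose a chief factor $K/\z(G)$ of $A$ with $K\leq G$. By Proposition \ref{prop:above}, $G=K\n_G(P)$.

If $K/\z(G)$ is a $p$-group, then $K\leq\z(G)P$. Hence $G=\n_G(P)$, a contradiction.

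If $K/\z(G)$ is a $p'$-group, then $K=L\z(G)$ with $L=\mathbf O_{p'}(K)$. The Frattini argument gives $A=L\n_A(P)$, so $LP\unlhd A$. Lemma \ref{lem:glauberman} and Proposition \ref{prop:lift} now give $G\succeq_A\n_G(P)$, a contradiction.

Therefore $K/\z(G)\cong S^n$ for a non-abelian simple group $S$ of order divisible by $p$. Since $|S|\leq|G:\z(G)|$, the hypothesis of Theorem \ref{thm:simple} holds by minimality. The group $K_1=[K,K]$ is perfect, with $K_1/\z(K_1)\cong S^n$. Put $Q=P\cap K_1$. Theorem \ref{thm:simple} and Lemma \ref{lem:product} give $K_1\succeq_A\n_{K_1}(Q)$. Hence $G\succeq_A\n_G(Q)$ by Proposition \ref{prop:lift}. But $Q$ is not normal in $K_1$, which contradicts \eqref{eq:minimal}.
\end{proof}

Corollary \ref{cor:main} follows by taking $A=G$.

\end{document}
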